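\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{BigThm}{Theorem}
\newtheorem{BigCor}[BigThm]{Corollary}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{{\bm{k}}}
\newcommand{\co}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\renewcommand{\Im}{\operatorname{Im}}
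\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Faltings heights on Kudla--Rapoport cycles]{Faltings heights on Kudla--Rapoport cycles and a period theorem for sublattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an algebraic point of degree $D$ and Faltings height $h$ on a unitary Shimura variety of signature $(n-q,q)$ with self-dual level. We prove that the discriminant of its lattice of special homomorphisms is $O\big((D\max(1,h,\log D))^q\big)$, and that the exponent $q$ is optimal for $n\ge 2q$. In signature $(n-1,1)$ the bound is linear, in every dimension.

This is deduced from a refinement of the Masser--W\"ustholz period theorem that holds for all abelian varieties. It bounds the covolume of any group of periods from below, with an exponent that measures only the failure of the group to span a complex subspace.
\end{abstract}

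\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\kk$ be a CM field of degree $2d$, with ring of integers $\co$. The reader may keep in mind the case of an imaginary quadratic field.

\subsection{Motivation: heights and special cycles}

Bruinier, Howard, and Yang \cite{BHY} computed the height pairing of a Kudla--Rapoport divisor with a cycle of CM points on a unitary Shimura variety of signature $(n-1,1)$. The delicate case is that of a point lying on the divisor, and it is governed by the hermitian lattice of special homomorphisms at the point. Much has since been proved about special cycles and CM points. Examples are the modularity of the arithmetic generating series \cite{BHKRY}, the averaged Colmez conjecture \cite{AGHM,YZ}, and the height formulas of \cite{Guo}.

We consider an arbitrary algebraic point, and ask how large its height must be if its special lattice has large discriminant. There is no exact formula for the height of such a point. The available answers come from transcendence theory. The period theorem of Masser and W\"ustholz \cite{MW1} and its consequences \cite{MW2} bound the discriminant by a power of the degree and the height. The sharpest versions we know are those of Gaudron and R\'emond \cite{GR1,GR2}. In all of them the exponent grows with the dimension of the abelian variety. Estimates of this type are a standard input in work on unlikely intersections; see for example \cite{DO}.

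We show that the correct exponent is determined by the signature, and is independent of the dimension.

\subsection{Statement of the main result}

Let $F\subset\C$ be a number field of degree $D$. Consider a pair $(A_0,A)$ of abelian varieties over $F$, of dimensions $d$ and $nd$. Each is equipped, over $F$, with an action of $\co$ and a principal polarization whose Rosati involution induces complex conjugation on $\co$. Call the polarizations $\psi_0$ and $\psi$. Let $\Phi\subset\Hom(\kk,\C)$ be the CM type of $A_0$, and set
\[
q=\sum_{\varphi\notin\Phi}\dim_\C \Lie(A_\C)_\varphi .
\]
If $\kk$ is imaginary quadratic, this says that $A$ has signature $(n-q,q)$, and the pairs with $q=1$ are the algebraic points of the Shimura variety of \cite{BHY}. If $d>1$, the pairs with $q=1$ are parametrized by compact ball quotients.

Following Kudla and Rapoport \cite{KR}, define the \emph{special lattice}
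\[
\Lambda=\Hom_\co(A_{0,\C},A_\C),\qquad
\langle x,y\rangle=\psi_0^{-1}\circ y^\vee\circ\psi\circ x\in\co .
\]
Its \emph{discriminant} is
\[
\Delta(A_0,A)=[\Lambda^\vee:\Lambda]^{1/2},
\]
where $\Lambda^\vee$ is the hermitian dual. If $d=1$ and $\Lambda$ is free with Gram matrix $T$, then $\Delta(A_0,A)=\det T$, and the point lies on the Kudla--Rapoport cycle $Z(T)$.

Write $h(A)$ for the stable Faltings height, and put
\[
h^+(A)=\max\big(1,h(A),\log D\big).
\]

\begin{BigThm}\label{BigA}
There is a constant $C=C(\kk,n)$ such that every pair $(A_0,A)$ as above, over every number field $F$, satisfies
\[
\Delta(A_0,A)\le C\cdot\big(D\,h^+(A)\big)^{q}.
\]
If $\kk$ is imaginary quadratic and $n\ge 2q\ge 2$, the exponent $q$ cannot be replaced by any smaller number.
\end{BigThm}

The proof rests on a result about arbitrary abelian varieties. Let $X$ be an abelian variety of dimension $g$ over a number field $F$ of degree $D$, and let $\cL$ be an ample line bundle on $X$. Set $\chi(X)=h^0(X,\cL)$ and
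\[
x(X,\cL)=\min_{Y\neq0}\ h^0(Y,\cL)^{1/\dim Y},
\]
where $Y$ runs over the abelian subvarieties of $X_{\overline F}$. For $\sigma:F\to\C$, the Riemann form of $\cL$ defines a norm on $\Lie(X_\sigma)$. Let $\Omega_\sigma$ be the period lattice. For a subgroup $N\subset\Omega_\sigma$, let $\vol(N)$ be its covolume in its real span $N_\R$, and define its \emph{defect} by
\[
b(N)=\dim_\R N_\R-\dim_\R(N_\R\cap iN_\R).
\]

\begin{BigThm}\label{BigB}
Put $x=x(X,\cL)$ and $\eta=\max(1,h(X),\log\chi(X),\log D)$. For each $\sigma$ in some set of complex embeddings of $F$, let $N_\sigma\subset\Omega_\sigma$ be a subgroup of nonzero defect. Then
\begin{equation}\label{eq:Bsum}
\sum_\sigma\left(\frac{x^{\rk(N_\sigma)/2}}{\vol(N_\sigma)}\right)^{2/b(N_\sigma)}\le C(g)\cdot D\eta .
\end{equation}
In particular, there is a $c(g)>0$ such that every subgroup $N\subset\Omega_\sigma$ satisfies
\begin{equation}\label{eq:B}
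\vol(N)\ge c(g)\cdot x^{\rk(N)/2}\cdot(D\eta)^{-b(N)/2}.
\end{equation}
\end{BigThm}

\begin{remark}
When $N$ has rank one, \eqref{eq:B} is a form of the period theorem \cite{MW1,GR1}. Combining that case with Minkowski's theorem gives \eqref{eq:B} with $(D\eta)^{-\rk(N)/2}$ in place of $(D\eta)^{-b(N)/2}$. The new assertion is that the complex directions in $N_\R$ cost nothing.
\end{remark}

Here is how Theorem \ref{BigA} follows. Let $A'\subset A$ be the complement of the subvariety generated by the special homomorphisms. The real torus $A'(\C)$ has a second complex structure, given by $\Phi$, which makes it an abelian variety $B_0$ isogenous to a power of $A_0$. The two complex structures agree on a subspace of complex codimension $q$. The identity map from $A'(\C)$ to $B_0(\C)$ is not algebraic, but it is Galois equivariant on the kernel of the polarization of $A'$. Gluing along that kernel gives an abelian variety over a number field, and the diagonal gives a group of periods with covolume about $1/\Delta(A_0,A)$ and defect at most $2q$. Applied to this group, the classical period theorem yields the exponent $\dim A'$, while Theorem \ref{BigB} yields $q$.

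We prove Theorem \ref{BigB} by evaluating sections of a power of $\cL$ at torsion points, without taking derivatives. This is Schneider's method, written in the language of Bost's slopes \cite{Bo1}. Transcendence arguments at torsion points, with explicit dependence on the height, go back to Masser \cite{Ma} and David \cite{Da}. The zero estimate is a special case of Philippon's \cite{Ph}. The additional ingredient is Proposition \ref{prop:sampling}, proved by a sampling argument in the style of Bernstein and Beurling. It says that on a real subtorus of defect $b$, about $M^{b/2}$ linear conditions per unit volume make a theta function smaller than $e^{-M}$.

\subsection{Applications and further directions}

Suppose $d=q=1$. If the special lattice of a point is generated by one vector of norm $m$, Theorem \ref{BigA} reads
\[
\max\big(1,h(A),\log D\big)\gg m/D .
\]
Thus the heights of such points of bounded degree on the divisor $Z(m)$ grow at least linearly in $m$, whatever the dimension of the Shimura variety.

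Theorem \ref{BigA} also bounds congruences between $A$ and $A_0$.

\begin{BigCor}\label{BigC}
Suppose $\Lambda=0$. Let $\fp\neq\overline\fp$ be a prime of $\kk$ for which there is an $\co$-linear and $\mathrm{Gal}(\overline F/F)$-equivariant injection $A_0[\fp]\to A[\fp]$. Then
\[
\Nm(\fp)\le C(\kk,n)\cdot\big(D\,h^+(A)\big)^q .
\]
\end{BigCor}

One would like a bound for $\Delta(A_0,A)$ that is polynomial in $D$ and does not involve the height. This would supply the large Galois orbits needed to study the Zilber--Pink conjecture for Kudla--Rapoport cycles. We do not prove such a bound, and we obtain no new case of that conjecture; for recent progress on products of modular curves, see \cite{Pa}. The optimality in Theorem \ref{BigA} refers to the exponent of the product $D\,h^+(A)$, and of $D$ by itself. It does not assert that the dependence on $h(A)$ is necessary.

\subsection{Notation and terminology}

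We write $a\ll b$ if $a\le Cb$, and $a\asymp b$ if also $b\ll a$. In Sections \ref{s:prelim}--\ref{s:period} implied constants depend only on $g$. In Section \ref{s:special} they depend only on $\kk$ and $n$. All norms are Euclidean, the \emph{minimum} of a lattice is the length of a shortest nonzero vector, and $\vol(0)=1$.

A \emph{Riemann form} on a complex torus $W/\Omega$ is an alternating form $E$, integral on $\Omega$, such that $E(iv,iw)=E(v,w)$ and $\|w\|^2=E(iw,w)$ is positive definite. If $E$ is the Riemann form of $\cL$, then
\[
h^0(Y,\cL)=\vol(\Omega\cap\Lie Y),\qquad \deg_\cL Y=(\dim Y)!\cdot h^0(Y,\cL)
\]
for every abelian subvariety $Y$.

\section{Lattices, heights, and a zero estimate}\label{s:prelim}

This section collects the standard facts used later.

\subsection{Volumes}

If $N$ is a saturated subgroup of a Euclidean lattice $\Omega$, then $\vol(\Omega)=\vol(N)\vol(\Omega/N)$, where $\Omega/N$ has the quotient norm. Any two subgroups satisfy
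\begin{equation}\label{eq:submodular}
\vol(N\cap N')\cdot\vol(N+N')\le\vol(N)\cdot\vol(N').
\end{equation}

Let $E$ be a symplectic form on $W=\Omega_\R$ which is integral on $\Omega$. Write $\Omega^\vee$ for the dual lattice and $\perp$ for orthogonal complements, both with respect to $E$. Call a norm \emph{adapted} to $E$ if $w\mapsto E(w,\cdot)$ is an isometry from $W$ to its dual. The norm of a Riemann form is adapted to it.

Fix an adapted norm. Let $N\subset\Omega$ be saturated of rank $\rho$, and set $U=N_\R^\perp$. The lattices $\Omega^\vee$ and $\Omega^\vee/(\Omega^\vee\cap U)$ are isometric to the Euclidean duals of $\Omega$ and $N$. Hence
\begin{equation}\label{eq:dual}
\vol(\Omega^\vee\cap U)=\vol(N)/\vol(\Omega).
\end{equation}
For an integer $\ell\ge1$, put $\Sigma=\ell^{-1}\Omega^\vee/\Omega$ and $T_U=U/(\Omega\cap U)$. The images of $\Omega$ and $\ell^{-1}\Omega^\vee$ in $W/U$ have covolumes $\vol(\Omega)/\vol(\Omega\cap U)$ and $\ell^{-\rho}\vol(N)^{-1}$. Taking the ratio gives
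\begin{equation}\label{eq:slices}
[\Sigma:\Sigma\cap T_U]\cdot\vol(\Omega\cap U)=\ell^{\rho}\cdot\vol(\Omega)\cdot\vol(N).
\end{equation}

\begin{lemma}\label{lem:pfaffian}
Let $\Psi$ be an integral alternating form on a Euclidean lattice $N$, with $|\Psi(v,w)|\le\|v\|\|w\|$ on $N_\R$. If $N_0\subset N$ is its radical, then $\vol(N)\ge\vol(N_0)$.
\end{lemma}

\begin{proof}
The form induced on $N/N_0$ is nondegenerate, and satisfies the same bound for the quotient norm. Its Pfaffian has absolute value at most $1$ in an orthonormal basis, and at least $1$ in a lattice basis. Thus $\vol(N/N_0)\ge1$.
\end{proof}

\subsection{Heights}\label{ss:heights}

The stable Faltings height is additive on products, and an isogeny of degree $m$ changes it by at most $\frac12\log m$ \cite{Fa}. All homomorphisms between two abelian varieties over a number field are defined over the field generated by their $3$-torsion points \cite{Si}.

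We use two deeper results. In both, $X$ is an abelian variety of dimension $g$ over a number field $F$ of degree $D$. The first is Masser's matrix lemma, in the form of \cite[Th\'eor\`eme 1.1]{GR1}.

\begin{theorem}\label{thm:matrix}
Let $\cL$ be ample on $X$, and let $r_\sigma$ be the minimum of $\Omega_\sigma$ for the norm defined by $\cL$. Then
\[
\frac1D\sum_{\sigma:F\to\C}r_\sigma^{-2}\ll\max\big(1,h(X),\log h^0(X,\cL)\big).
\]
\end{theorem}

For a line bundle on a complex abelian variety we always use a metric with translation invariant curvature. Sections are given the $L^2$ norm for the Haar probability measure. The second result is Bost's theorem on Moret-Bailly models \cite[Theorem 4.10]{Bo2}; see also \cite{Bo1}. Arithmetic degrees are normalized by dividing by the degree of the number field.

\begin{theorem}\label{thm:bost}
Let $\cM$ be a symmetric ample line bundle on $X$, put $R=h^0(X,\cM)$, and let $\Sigma\subset X(\overline F)$ be a finite set of torsion points. Over the ring of integers of some finite extension $F'/F$ there are hermitian vector bundles $\mathcal H$ and $\cM_P$, for $P\in\Sigma$, with the following properties.
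\begin{enumerate}
\item Their generic fibers are $H^0(X_{F'},\cM)$ and the fiber of $\cM$ at $P$. Their metrics come from a metric on $\cM$ as above at each complex embedding.
\item Evaluation at $P$ maps $\mathcal H$ into $\cM_P$.
\item $\widehat\deg\,\cM_P=0$, and $R^{-1}\widehat\deg\,\mathcal H=-\frac12h(X)+\frac14\log R+O(1)$.
\end{enumerate}
\end{theorem}

\subsection{The zero estimate}

For a finite subgroup, the zero estimate of \cite{Ph} has a short proof, which we include.

\begin{lemma}\label{lem:zero}
Let $\cM$ be ample on a complex abelian variety $X$. If a nonzero section of $\cM$ vanishes on a finite subgroup $\Sigma$, then there is an abelian subvariety $Y\neq X$ with
\[
[\Sigma:\Sigma\cap Y]\cdot\deg_\cM Y\le\deg_\cM X .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the divisor of the section. The irreducible components of any intersection of translates of $\Theta$ have total degree at most $\deg_\cM X$. Indeed, finitely many translates suffice. Starting from $X$, intersect with them one at a time. An irreducible variety is either left unchanged, or is replaced by the components of its proper intersection with the next translate. Neither operation increases the total degree.

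The set $Z=\bigcap_{P\in\Sigma}(\Theta-P)$ contains $\Sigma$ and is stable under it. Let $Z_0$ be a component of maximal dimension, and let $Y\ne X$ be the identity component of its stabilizer. Consider
\[
Z'=\{P\in X: P+Z_0\subset Z\}=\bigcap_{z\in Z_0}(Z-z).
\]
For $P\in Z'$, the variety $P+Z_0$ is one of the finitely many components of $Z$. So $Z'$ is a finite union of cosets of $Y$. It contains $\Sigma$ and is an intersection of translates of $\Theta$, and the lemma follows.
\end{proof}

\section{Theta functions on real subtori}\label{s:theta}

Let $X=W/\Omega$ be a complex abelian variety of dimension $g$, let $\cM$ be ample, and put $R=h^0(X,\cM)$. In this section lengths and volumes are measured by the Riemann form of $\cM$. We assume that \emph{the minimum of $\Omega$ is at least $1$}.

The pointwise norm of a section $s$, pulled back to $W$, has the form
\[
|s|(w)=|\theta(w)|\,e^{-\pi\|w\|^2/2}
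\]
with $\theta$ entire. For any $p\in W$, the function $\|p+w\|^2-\|w\|^2$ is the real part of an affine holomorphic function of $w$. Therefore
\begin{equation}\label{eq:gauge}
|s|(p+w)=|\theta_p(w)|\,e^{-\pi\|w\|^2/2}
\end{equation}
with $\theta_p$ entire. The ball of radius $1/3$ about $p$ injects into $X$, and $X$ has volume $R$. The mean value inequality for $|\theta_p|^2$ on this ball gives
\begin{equation}\label{eq:sup}
\max_X|s|\ll R^{1/2}\|s\|_{L^2}.
\end{equation}

\subsection{A Bernstein inequality}

Let $U\subset W$ be a real subspace spanned by elements of $\Omega$, and let $\cT\subset X$ be a finite union of translates of the real torus $U/(\Omega\cap U)$. Decompose $U=U_0\oplus U_1$ orthogonally for the Euclidean norm, with $U_0=U\cap iU$. Put $b=\dim_\R U_1$.

\begin{lemma}\label{lem:bernstein}
Let $M\ge1$, let $s$ be a section of $\cM$, and put $\mu=\max_\cT|s|$. If $\max_X|s|\le e^M\mu$, then
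\[
\big|\,|s|(p+u_0+u_1)-|s|(p)\,\big|\le e^{1+\pi}\mu\cdot\big(\|u_0\|+\sqrt M\,\|u_1\|\big)
\]
for all $p\in\cT$, $u_0\in U_0$, and $u_1\in U_1$.
\end{lemma}

\begin{proof}
Fix a point of $\cT$ with lift $p\in W$, and a unit vector $u\in U$. Define the entire function $f(\zeta)=\theta_p(\zeta u)e^{-\pi\zeta^2/2}$. Since $|\zeta|^2=\Re(\zeta^2)+2(\Im\zeta)^2$, equation \eqref{eq:gauge} gives
\begin{equation}\label{eq:line}
|f(\zeta)|=|s|(p+\zeta u)\cdot e^{\pi(\Im\zeta)^2}.
\end{equation}
Thus $|f|\le\mu$ on the real axis, and $|f|\le\mu e^{(1+\pi)M}$ on the strip $|\Im\zeta|\le\sqrt M$. The three lines theorem, applied to each half of the strip, shows that
\[
|f(\zeta)|\le\mu\, e^{(1+\pi)\sqrt M\,|\Im\zeta|}
\]
there. Cauchy's inequality on discs of radius $1/\sqrt M$ now gives $|f'|\le e^{1+\pi}\sqrt M\,\mu$ on the real axis.

If $u\in U_0$, the whole complex line $p+\C u$ maps into $\cT$. Then \eqref{eq:line} gives $|f(\zeta)|\le\mu e^{\pi(\Im\zeta)^2}$ everywhere. Using discs of radius $1$, we get $|f'|\le e^\pi\mu$ on the real axis.

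For real $t$ we have $|f(t)|=|s|(p+tu)$. The lemma follows by moving first along $u_0$ and then along $u_1$.
\end{proof}

\subsection{Small sections}

\begin{proposition}\label{prop:sampling}
For every $M\ge1$ there is a subspace $\mathcal V\subset H^0(X,\cM)$ of codimension $\ll\vol(\cT)\cdot M^{b/2}$ such that every $s\in\mathcal V$ satisfies
\[
\max_\cT|s|\le e^{-M}\max_X|s| .
\]
\end{proposition}

\begin{proof}
The convex symmetric body
\[
\mathcal B=\{u_0+u_1\in U:\ \|u_0\|+\sqrt M\,\|u_1\|\le 1/100\}
\]
has volume $\asymp M^{-b/2}$, and it injects into $X$ by the assumption on $\Omega$. Choose a maximal subset $\mathcal P\subset\cT$ such that the sets $p+\frac12\mathcal B$, for $p\in\mathcal P$, are disjoint. Then $|\mathcal P|\ll\vol(\cT)M^{b/2}$ and $\mathcal P+\mathcal B=\cT$.

Let $\mathcal V$ be the space of sections vanishing on $\mathcal P$. Suppose that some $s\in\mathcal V$ has $\mu=\max_\cT|s|>e^{-M}\max_X|s|$. Then $\mu>0$, and Lemma \ref{lem:bernstein} gives $\mu\le e^{1+\pi}\mu/100$. This is impossible, since $e^{1+\pi}<63$.
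\end{proof}

\section{The period inequality}\label{s:period}

We now prove Theorem \ref{BigB}. Keep its notation, and abbreviate $\chi=\chi(X)$. Note that $1\le x\le\chi$. Volumes of lattices are measured by $\cL$.

\subsection{The evaluation map}

By Theorem \ref{thm:matrix} there is a positive integer $k\ll(D\eta)^{1/2}$ such that $kr_\sigma\ge1$ for every $\sigma$. Put
\[
m=2k^2\lceil x\rceil,\qquad \ell=3gk,\qquad
\cM=(\cL\otimes[-1]^*\cL)^{\otimes m/2}.
\]
The line bundle $\cM$ is symmetric, and its Riemann form is $m$ times that of $\cL$. The assumption of Section \ref{s:theta} therefore holds for $\cM$ at every embedding. We have
\begin{equation}\label{eq:parameters}
2k^2x\le m\le4k^2x,\qquad R:=h^0(X,\cM)=m^g\chi,\qquad\log R\ll\eta .
\end{equation}
Let $\Sigma$ be the kernel of $\ell\phi_\cL:X\to X^\vee$. It is defined over $F$, and at each embedding it equals $\ell^{-1}\Omega_\sigma^\vee/\Omega_\sigma$.

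\begin{lemma}\label{lem:injective}
No nonzero section of $\cM$ vanishes on $\Sigma$.
\end{lemma}

\begin{proof}
Work at any complex embedding. If such a section exists, let $Y$ be as in Lemma \ref{lem:zero}. Let $Y'$ be its orthogonal complement for $\cL$, of dimension $e\ge1$. Formula \eqref{eq:slices}, with $N$ the period lattice of $Y'$, says that
\[
[\Sigma:\Sigma\cap Y]\cdot h^0(Y,\cL)=\ell^{2e}\chi\cdot h^0(Y',\cL)\ge\ell^{2e}\chi x^e .
\]
Lemma \ref{lem:zero} then gives $(g-e)!\,m^{g-e}\ell^{2e}x^e\le g!\,m^g$, and hence $\ell^2x\le gm$. By \eqref{eq:parameters} this forces $9g^2\le4g$, which is false.
\end{proof}

Apply Theorem \ref{thm:bost} to $\cM$ and $\Sigma$. By the lemma there are $P_1,\dots,P_R\in\Sigma$ for which evaluation induces a nonzero map
\[
\delta:\textstyle\bigwedge^R\mathcal H\longrightarrow\cM_{P_1}\otimes\cdots\otimes\cM_{P_R}.
\]
This map is integral and its target has degree zero. The product formula gives
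\begin{equation}\label{eq:lower}
\frac1{[F':\Q]}\sum_{\tau:F'\to\C}\log\|\delta\|_\tau\ \ge\ \widehat\deg\,\mathcal H\ \ge\ -O(R\eta).
\end{equation}

\subsection{Archimedean estimates}

The norm $\|\delta\|_\tau$ is the absolute value of $\det(s_j(P_i))$, where $s_1,\dots,s_R$ is any orthonormal basis and the fibers are trivialized isometrically. By \eqref{eq:sup}, each column has length at most $C_1R$ for a constant $C_1$. Hadamard's inequality gives
\begin{equation}\label{eq:trivial}
\log\|\delta\|_\tau\le R\log(C_1R)
\end{equation}
for every $\tau$. At the embeddings appearing in \eqref{eq:Bsum} we can do better. Let $Q_\sigma$ be the term of that sum indexed by $\sigma$.

\begin{lemma}\label{lem:gain}
There is a $c_1=c_1(g)>0$ such that, for every $\tau$ extending such a $\sigma$,
\[
\log\|\delta\|_\tau\le R\log(C_1R)-\tfrac12R\,(c_1Q_\sigma-1).
\]
\end{lemma}

\begin{proof}
Replacing $N=N_\sigma$ by its saturation can only increase $Q_\sigma$, so assume $N$ is saturated. Put $\rho=\rk N$, $b=b(N)$, and $U=N_\R^\perp$. The space $U$ has dimension $2g-\rho$, and $U\cap iU=(N_\R+iN_\R)^\perp$ has dimension $2g-\rho-b$. So the integer $b$ agrees with the one attached to $U$ in Section \ref{s:theta}.

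Take $\cT=\Sigma+T_U\subset X_\sigma(\C)$. By \eqref{eq:slices} and \eqref{eq:parameters}, its volume for the metric of $\cM$ is
\[
m^{g-\rho/2}\ell^\rho\chi\vol(N)
=R\,(\ell^2/m)^{\rho/2}\vol(N)
\ll R\,x^{-\rho/2}\vol(N)=R\,Q_\sigma^{-b/2}.
\]

Put $M=c_1Q_\sigma$. If $M<1$, the claim follows from \eqref{eq:trivial}. Otherwise, Proposition \ref{prop:sampling} provides a subspace $\mathcal V$ of codimension $\ll c_1^{b/2}R$. As $b\ge1$, we can fix $c_1$ in terms of $g$ so that $\dim\mathcal V\ge R/2$.

Because $\Sigma$ is defined over $F$, the points $\tau(P_i)$ lie in $\cT$ for \emph{every} $\tau$ extending $\sigma$. Choose the orthonormal basis $(s_j)$ to contain a basis of $\mathcal V$. At least $R/2$ columns of $(s_j(P_i))$ then have length at most $e^{-M}C_1R$, and Hadamard's inequality proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BigB}]
The embeddings of $F'$ extending a given $\sigma$ make up a fraction $1/D$ of all embeddings. Insert \eqref{eq:trivial} and Lemma \ref{lem:gain} into \eqref{eq:lower}, and divide by $R$. This gives
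\[
\frac1{2D}\sum_\sigma(c_1Q_\sigma-1)\le\log(C_1R)+O(\eta)\ll\eta,
\]
which proves \eqref{eq:Bsum}. Keeping one term gives \eqref{eq:B} when $b(N)>0$. If $b(N)=0$, then $N$ has finite index in the period lattice of an abelian subvariety, and $\vol(N)\ge x^{\rk(N)/2}$ by the definition of $x$.
\end{proof}

\section{The discriminant of the special lattice}\label{s:special}

Fix $(A_0,A)$ as in Theorem \ref{BigA}, and write $\Delta=\Delta(A_0,A)$. We may replace $F$ by extensions of degree $O(1)$. In particular, by Section \ref{ss:heights}, we may assume that all elements of $\Lambda$ are defined over $F$.

\subsection{Two complex structures}

Put $H_0=H_1(A_0(\C),\Z)$ and $H=H_1(A(\C),\Z)$, with their unimodular Riemann forms $E_0$ and $E$. The $\co$-module $H_0$ is invertible, so
\[
H=L\otimes_\co H_0,\qquad L=\Hom_\co(H_0,H).
\]
The submodule $\Lambda\subset L$ is saturated, and $\Lambda\otimes H_0$ is the period lattice of an abelian subvariety $A''\cong\Lambda\otimes_\co A_0$ of $A$. For $\lambda,\lambda'\in\Lambda$ and $s,t\in H_0$ we have
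\[
E(\lambda(s),\lambda'(t))=E_0(\langle\lambda,\lambda'\rangle s,t).
\]
Hence the symplectic dual of $\Lambda\otimes H_0$ is $\Lambda^\vee\otimes H_0$, and $\vol(\Lambda\otimes H_0)=\Delta$.

Let $\Gamma\subset H$ be the orthogonal complement of $\Lambda\otimes H_0$, and put $V=\Gamma_\R$. Then $\Gamma$ is the period lattice of an $\co$-stable abelian subvariety $A'\subset A$, defined over $F$, and
\begin{equation}\label{eq:nohom}
\Hom_\co(A_{0,\C},A'_\C)=0 .
\end{equation}
Since $H$ is unimodular, its orthogonal projection to $V$ is $\Gamma^\vee$, and
\[
[\Gamma^\vee:\Gamma]=\Delta^2,\qquad\vol(\Gamma)=\Delta .
\]
The isogeny $A'\times A''\to A$ also has degree $\Delta^2$. If $\Gamma=0$ then $\Delta=1$ and there is nothing to prove, so assume $\Gamma\neq0$.

Let $J$ be the complex structure on $V$ defining $A'$, and write $|v|^2=E(Jv,v)$. Let $J_0\in\kk\otimes\R$ be the element with $\varphi(J_0)=i$ for all $\varphi\in\Phi$. It defines a second complex structure on $V$, commuting with $J$. The two structures agree on $\Lie(A''_\C)$, so the definition of $q$ shows that
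\begin{equation}\label{eq:Vplus}
V_+=\ker(J-J_0)\quad\text{has real codimension $2q$ in $V$.}
\end{equation}
By \eqref{eq:nohom} we have $q\ge1$.

Put $L'=\Hom_\co(H_0,\Gamma)$. The Serre tensor product $B_0=L'\otimes_\co A_0$ is an abelian variety over $F$, and $B_0(\C)$ is $V/\Gamma$ with the complex structure $J_0$. For given $\kk$ and $n$ there are finitely many possibilities for $B_0$ and $A''$ over $\C$. Their heights are therefore $O(1)$.

\subsection{The auxiliary abelian variety}

\begin{lemma}\label{lem:glue}
The subgroup $G=\{(v,v):v\in\Gamma^\vee/\Gamma\}$ of $(A'\times B_0)(\C)$ is defined over $F$.
\end{lemma}

\begin{proof}
Write any $y\in L$ as $y'+y''$, with $y'\in L'_\Q$ and $y''\in\Lambda_\Q$. The vectors $y'(t)$, for $y\in L$ and $t\in H_0$, generate $\Gamma^\vee$. Choose an integer $\nu\ge1$ with $\nu y'\in L'$ and $\nu y''\in\Lambda$. These define homomorphisms $A_0\to B_0$ and $A_0\to A$ over $F$.

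Let $P\in A_0[\nu]$ be the class of $t/\nu$. In $B_0$ the vector $y'(t)$ represents $(\nu y')(P)$. In $A'\subset A$ it represents $-(\nu y'')(P)$, because $y(t)\in H$. So $G$ is generated by images of groups $A_0[\nu]$ under homomorphisms $A_0\to A\times B_0$ defined over $F$.
\end{proof}

Define $B=(A'\times B_0)/G$. It is an abelian variety over $F$ with an action of $\co$. Its Lie algebra is $V\times V$ with the complex structure $(J,J_0)$, and its period lattice is
\[
\Omega=\{(u,v)\in\Gamma^\vee\times\Gamma^\vee:\ u-v\in\Gamma\}.
\]
The isogenies $A'\times A''\to A$ and $A'\times B_0\to B$ both have degree $\Delta^2$, and so
\begin{equation}\label{eq:heightB}
h(B)\le h(A)+2\log\Delta+O(1).
\end{equation}

\subsection{Moving away from the cusps}

We would like to polarize $B_0$ by a form whose norm is close to $|\cdot|$. This is impossible when $\Gamma$ has very short vectors, as happens near the boundary of the Shimura variety. We therefore modify the norm first.

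Call a norm on a $\kk\otimes\R$-module \emph{compatible} if the adjoint of each $a\in\kk$ is $\overline a$. The norm $|\cdot|$ is compatible. For a compatible norm, the operator norm of $a$ is at most $\max_\varphi|\varphi(a)|$. Fix a $\Z$-basis $\omega_1,\dots,\omega_{2d}$ of $\co$. The next lemma is standard reduction theory.

\begin{lemma}\label{lem:reduced}
Let $\Xi$ be a projective $\co$-module of rank $r\le n$, with a compatible norm on $\Xi_\R$. Inductively, let $v_j$ be a shortest vector of $\Xi$ outside the $\kk$-span of $v_1,\dots,v_{j-1}$. Then $\bigoplus_j\co v_j$ has index $O(1)$ in $\Xi$, and
\[
\Big\|\sum_j a_jv_j\Big\|^2\asymp\sum_j\Tr(a_j\overline a_j)\,\|v_j\|^2\qquad(a_j\in\kk\otimes\R).
\]
\end{lemma}

\begin{proof}
The successive minima of $\Xi$ of index greater than $2d(j-1)$ are at least $\|v_j\|$. Also $\|\omega_kv_j\|\asymp\|v_j\|$. Minkowski's second theorem and Hadamard's inequality give
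\[
\prod_{j,k}\|\omega_kv_j\|\ll\vol(\Xi)\le\vol\Big(\bigoplus_j\co v_j\Big)\le\prod_{j,k}\|\omega_kv_j\| .
\]
This bounds the index. It also shows that the Gram matrix of the unit vectors $\omega_kv_j/\|\omega_kv_j\|$ has determinant $\gg1$. Its eigenvalues are therefore $\asymp1$.
\end{proof}

\begin{proposition}\label{prop:cusp}
There are a $\kk$-subspace $I\subset\Gamma_\Q$ and a compatible norm $|\cdot|_0$ on $V$, adapted to $E$, with the following properties. Here $\vol_0$ denotes volume for $|\cdot|_0$.
\begin{enumerate}
\item $\vol_0(\Gamma)=\Delta$ and $\vol_0(\Gamma\cap I)\ll1$.
\item $|v|\le|v|_0$ for all $v\in I_\R^\perp$.
\item $|v|_0\gg1$ for all nonzero $v\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\kappa=(1+2nd)\max_{k,\varphi}|\varphi(\omega_k)|$ and $\epsilon=\frac12\kappa^{-n}$. Call a $\kk$-subspace of $\Gamma_\Q$ of dimension $j$ \emph{short} if it has a $\Q$-basis of vectors in $\Gamma$ of length at most $\epsilon\kappa^j$. The zero subspace is short. Let $I$ be a short subspace of maximal dimension $j$. On its short basis, $E$ takes integer values of absolute value less than $1$, so $I$ is isotropic.

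We claim that
\begin{equation}\label{eq:gap}
\text{every $v\in\Gamma\smallsetminus I$ has distance greater than $\epsilon$ from $I_\R$.}
\end{equation}
If not, subtracting an integer combination of the short basis gives a $v\in\Gamma\smallsetminus I$ with $|v|\le(1+2nd)\epsilon\kappa^j$. Then $|\omega_kv|\le\epsilon\kappa^{j+1}$ for all $k$. So $I+\kk v$ is short, contradicting maximality.

Apply Lemma \ref{lem:reduced} to $\Gamma\cap I$. The resulting vectors $v_1,\dots,v_j$ have length at most $1/2$. Define a compatible quadratic form on $I_\R$ by
\[
Q\Big(\sum_r a_rv_r\Big)=C_2\sum_r\Tr(a_r\overline a_r),
\]
where $C_2\asymp1$ is large enough that $Q(u)\ge|u|^2$. Since $\bigoplus\co v_r$ has bounded index in $\Gamma\cap I$, all successive minima of $\Gamma\cap I$ for $Q$ are $\asymp1$. Write $Q(u)=|Su|^2$ with $S$ positive and self-adjoint on $I_\R$. As both forms are compatible, $S$ commutes with $\kk$.

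Because $I$ is isotropic, there is a $\kk$-stable decomposition
\[
V=I_\R\oplus JI_\R\oplus V',
\]
orthogonal for $|\cdot|$, with $I_\R^\perp=I_\R\oplus V'$. Extend $S$ to $V$ by $S(Ju)=JS^{-1}u$ for $u\in I_\R$, and by the identity on $V'$. The extension commutes with $\kk$ and preserves $E$. Thus $|v|_0=|Sv|$ is compatible and adapted to $E$, and (1) and (2) hold.

For (3), let $v\in\Gamma$ be nonzero. If $v\in I$, the claim follows from the choice of $Q$. If $v\in I_\R^\perp\smallsetminus I$, then $|v|_0\ge|v|>\epsilon$ by (2) and \eqref{eq:gap}. If $v\notin I_\R^\perp$, then $E(v,u)$ is a nonzero integer for some $u\in\Gamma\cap I$ with $|u|_0\ll1$. In that case $|v|_0\ge|u|_0^{-1}\gg1$.
\end{proof}

\begin{lemma}\label{lem:polarization}
The abelian variety $B_0$ has a Riemann form $E'$ with $E'(J_0v,v)\asymp|v|_0^2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:reduced} to $\Gamma$ and $|\cdot|_0$, and let $\nu\ll1$ be the index of $\bigoplus\co v_j$. Fix a purely imaginary $\xi\in\co$, depending only on $\Phi$, such that $\xi J_0$ is totally positive. Put
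\[
E'\Big(\sum_j a_jv_j,\sum_j a_j'v_j\Big)=\nu^2\sum_j\big\lceil|v_j|_0^2\big\rceil\cdot\Tr\big(\xi a_j\overline{a_j'}\big).
\]
This form is alternating, invariant under $J_0$, and integral on $\Gamma$. Proposition \ref{prop:cusp}(3) gives $\lceil|v_j|_0^2\rceil\asymp|v_j|_0^2$, so the estimate follows from Lemma \ref{lem:reduced}.
\end{proof}

\subsection{Abelian subvarieties of $B$}

From now on, volumes of subgroups of $\Omega$ are measured by the compatible norm
\[
\|(u,v)\|^2=|u|^2+|v|_0^2 .
\]
Projecting to the second factor shows that $\vol(\Omega)=\vol(\Gamma)\vol_0(\Gamma^\vee)=1$. For an abelian subvariety $Y\subset B_\C$, write $\vol(Y)=\vol(\Omega\cap\Lie Y)$.

\begin{proposition}\label{prop:stable}
Every abelian subvariety $Y\subset B_\C$ satisfies $\vol(Y)\gg1$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Suppose that $Y$ is $\co$-stable. The category of complex abelian varieties with $\kk$-action, up to isogeny, is semisimple. In it, $B_0$ is a power of the simple object $A_0$, which does not occur in $A'$ by \eqref{eq:nohom}. Hence $\Lie Y=W_1\times W_2$, with $W_1$ stable under $J$.

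Consider the alternating form
\[
\Psi\big((u,v),(u',v')\big)=E(u,u')-E(v,v')=E(u-v,u')+E(v,u'-v').
\]
The last expression shows that $\Psi$ is integral on $\Omega$. Both $|\cdot|$ and $|\cdot|_0$ are adapted to $E$, so $|\Psi(w,w')|\le\|w\|\|w'\|$. The form $E$ is nondegenerate on $W_1$. Therefore the radical $N_0$ of $\Psi$ on $\Omega\cap\Lie Y$ lies in $\Omega\cap(0\times V)=0\times\Gamma$. By Proposition \ref{prop:cusp}(3) and Minkowski's theorem, $\vol(N_0)\gg1$. Lemma \ref{lem:pfaffian} now gives $\vol(Y)\gg1$.

\emph{Step 2.} Fix $\omega\in\co$ with $\kk=\Q(\omega)$. There is a constant $C_3>1$ such that $\vol(\omega Y)\le C_3\vol(Y)$ for every $Y$. Put
\[
f(Y)=\vol(Y)\cdot C_3^{-(\dim Y)^2}.
\]
A lattice has only finitely many subgroups of bounded covolume, so $f$ attains its minimum at some $Y_0$, possibly zero.

Suppose $\omega Y_0\neq Y_0$. Let $Y_+=Y_0+\omega Y_0$, and let $Y_-$ be the identity component of $Y_0\cap\omega Y_0$. Their dimensions are $\dim Y_0\pm s$ for some $s\ge1$. By \eqref{eq:submodular},
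\[
f(Y_+)f(Y_-)\le C_3^{1-2s^2}f(Y_0)^2<f(Y_0)^2,
\]
which contradicts minimality. So $Y_0$ is stable under $\omega$, and hence under $\co$. By Step 1, every $Y$ satisfies $\vol(Y)\ge f(Y)\ge f(Y_0)\gg1$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of the inequality in Theorem \ref{BigA}]
Consider the group of periods
\[
N=\{(v,v):\ v\in\Gamma^\vee\cap I_\R^\perp\}\subset\Omega .
\]
By Proposition \ref{prop:cusp} and \eqref{eq:dual},
\begin{equation}\label{eq:small}
\vol(N)\ll\vol_0(\Gamma^\vee\cap I_\R^\perp)=\frac{\vol_0(\Gamma\cap I)}{\vol_0(\Gamma)}\ll\Delta^{-1}.
\end{equation}
The space $I_\R^\perp\cap V_+$ is stable under $J_0$, and $J=J_0$ on it. Its diagonal image is thus a complex subspace of $\Lie(B_\C)$ contained in $N_\R$. By \eqref{eq:Vplus},
\begin{equation}\label{eq:defect}
b(N)\le2q .
\end{equation}

As $\Delta^2\Omega\subset\Gamma\times\Gamma$, the form $\Delta^4(E\oplus E')$ is a Riemann form on $B$. The corresponding polarization $\phi$ is defined over an extension of $F$ of degree $O(1)$, to which we pass. Let $\cL$ be the pullback of the Poincar\'e bundle by $(1,\phi)$. Its Riemann form is $2\Delta^4(E\oplus E')$, so by Lemma \ref{lem:polarization} its norm is $\asymp\Delta^2\|\cdot\|$. It follows that
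\[
\log h^0(B,\cL)\ll1+\log\Delta,\qquad x(B,\cL)\gg\Delta^4,
\]
where the second bound is Proposition \ref{prop:stable}. The covolume of $N$ for $\cL$ is $\asymp\Delta^{2\rk N}\vol(N)$.

Now apply \eqref{eq:B} to $(B,\cL)$ and $N$. The factor $\Delta^{2\rk N}$ cancels. Using \eqref{eq:heightB}, \eqref{eq:small}, and \eqref{eq:defect}, we find that $y=\Delta^{1/q}$ satisfies
\begin{equation}\label{eq:absorb}
y\ll D\,\big(h^+(A)+\log y\big).
\end{equation}
If $\log y\le h^+(A)$, this is the desired bound. Otherwise $y/\log y\ll D$, and so $y\ll D\log(2D)\ll D\,h^+(A)$.
\end{proof}

\subsection{Congruences and optimality}

The remaining assertions both use Kneser's construction of neighboring lattices.

\begin{lemma}\label{lem:neighbor}
Under the hypotheses of Corollary \ref{BigC}, there is a principally polarized $A_1$ over $F$, with compatible $\co$-action and $\co$-isogenous to $A\times A_0$, such that
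\[
\Delta(A_0,A_1)=\Nm(\fp),\qquad h(A_1)\le h(A)+h(A_0)+\log\Nm(\fp).
\]
\end{lemma}

\begin{proof}
Let $\Xi=H\oplus H_0$, with its unimodular Riemann form. The graph of the given injection is $\Xi^+/\Xi$ for an $\co$-lattice $\Xi^+\supset\Xi$. Let $\Xi^-\subset\Xi$ be the dual of $\Xi^+$. Then
\[
\Xi^+/\Xi^-\cong\co/\fp\oplus\co/\overline\fp,
\]
and each summand is its own annihilator under the induced pairing. The preimage $\Xi_1\subset\Xi^+$ of the summand $\co/\fp$ is therefore self-dual.

The Galois action on the adelic Tate module is $\co$-linear, preserves the Weil pairing up to a unit, and preserves the completion of $\Xi^+$. So it preserves the completion of $\Xi_1$. Thus $\Xi_1$ is the period lattice of a principally polarized $A_1$ over $F$. Both $\Xi$ and $\Xi_1$ have index $\Nm(\fp)$ in $\Xi^+$, which gives the height bound.

Since $\Lambda=0$, the subvariety of $A_1$ generated by the special homomorphisms has period lattice $\Xi_1\cap H_{0,\Q}$. Away from $\overline\fp$ this agrees with $\Xi^+\cap H_{0,\Q}$, which is $H_0$ because the graph meets $0\times A_0$ trivially. At $\overline\fp$ it agrees with $\Xi^-\cap H_{0,\Q}$. The latter is dual to the projection $\fp^{-1}H_0$ of $\Xi^+$, and so equals $\overline\fp H_0$. Hence $\Xi_1\cap H_{0,\Q}=\overline\fp H_0$, which has covolume $\Nm(\fp)$.
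\end{proof}

\begin{proof}[Proof of Corollary \ref{BigC}]
The pair $(A_0,A_1)$ has the same invariant $q\ge1$ as $(A_0,A)$. Theorem \ref{BigA} and Lemma \ref{lem:neighbor} give \eqref{eq:absorb} with $y=\Nm(\fp)^{1/q}$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of the optimality in Theorem \ref{BigA}]
Let $\kk$ be imaginary quadratic. Fix an elliptic curve $A_0$ with an action of $\co$ over a number field $F_0$, and let $\overline A_0$ be the same curve with the conjugate action. The pair $(A_0,\overline A_0)$ has $q=1$ and $\Lambda=0$.

Let $p=\fp\overline\fp$ be a split prime. The Galois actions on $A_0[\fp]$ and $\overline A_0[\fp]$ are given by two characters with values in $\mathbb F_p^\times$. These become equal over an extension $F/F_0$ of degree at most $p-1$. Lemma \ref{lem:neighbor} then produces an abelian surface $A_1$ over $F$, of signature $(1,1)$, with $\Delta(A_0,A_1)=p$ and $h(A_1)\le\log p+O(1)$.

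The product $A=A_1^q\times A_0^{n-2q}$ has signature $(n-q,q)$, and
\[
\Delta(A_0,A)=p^q,\qquad D\ll p,\qquad h^+(A)\ll\log p .
\]
Letting $p\to\infty$ rules out every exponent smaller than $q$.
\end{proof}

\end{document}
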